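# Non-uniqueness and symmetry breaking for continuous entropy solutions of the one-dimensional Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that entropy solutions of the one-dimensional Euler equations of an ideal gas are not unique, for every adiabatic exponent $\gamma>1$, $\gamma\ne3$. Our solutions are Hölder continuous, global in time and arbitrarily close to a constant state. They conserve mass, momentum, energy and entropy locally. Data with local-in-time non-uniqueness are dense, and any sufficiently small Lipschitz change of the entropy can be realized without shocks. Consequently, shock-free entropy solutions need not inherit the symmetries of their data, and classical symmetries need not preserve them.

## 1. Introduction

Symmetry methods for weak solutions rest on two principles. First, a symmetry of the equation should map weak solutions to weak solutions. Đapić, Kunzinger and Pilipović [1] gave criteria for this, with one-dimensional hyperbolic systems as their main application, and observed that it can fail at shocks. Second, an admissible solution should inherit the symmetries of its data. This is the reason for seeking invariant solutions, and it rests on uniqueness. We show that uniqueness and both principles fail in gas dynamics, even without shocks.

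In the Lagrangian mass coordinate $x$, the Euler equations of an ideal gas are

$$v_t-u_x=0,\qquad u_t+p_x=0,\qquad \Big(\frac{pv}{\gamma-1}+\frac{u^2}{2}\Big)_t+(pu)_x=0. \tag{1}$$

Here $v>0$ is the specific volume, $u$ the velocity and $p>0$ the pressure. The system is strictly hyperbolic, with two genuinely nonlinear fields and one linearly degenerate field. The entropy $S=\log(vp^{1/\gamma})$ is strictly concave in the conserved variables.

A *solution* is a distributional solution $V=(v,u,p)$. It is an *entropy solution* if $S_t\ge0$, and *adiabatic* if $S_t=0$. An adiabatic solution satisfies $\Phi(S)_t=0$ for every continuous $\Phi$.

### Previous results

In one dimension, entropy solutions are unique in the small $BV$ class; see Bressan–Guerra [2] and Bressan–De Lellis [3]. Lipschitz solutions are unique among bounded entropy solutions, by work of Dafermos and DiPerna [4]. For $2\times2$ systems, Chen, Krupa and Vasseur [5] extended this to small $BV$ solutions, provided the competitors have strong traces.

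In several dimensions uniqueness fails [6], even for continuous entropy solutions (Giri–Kwon [7]). Those constructions use oscillations that do not exist in one dimension. The strongest one-dimensional counterexamples known to me are these.

* Chen, Vasseur and Yu [8] constructed non-unique continuous weak solutions for a class of $2\times2$ systems. No entropy inequality is obtained.
* Krupa [9] constructed non-unique bounded entropy solutions of a $p$-system whose pressure law was found by computer search. That system is not genuinely nonlinear, and the solutions lack strong traces.

Krupa [9] asks whether there is a natural one-dimensional system for which some data give uniqueness and others do not, when all solutions considered have the same regularity. He relates this to Bressan's Open Problem 6 in [10]. Cheng, Faile and Krupa [11] prove uniqueness of small periodic $C^\alpha$ solutions of genuinely nonlinear $2\times2$ systems for $\alpha>1/2$, and ask what happens for less regular continuous solutions with entropy.

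### Results

The *mirror symmetry* of (1) is $(v,u,p)(t,x)\mapsto(v,-u,p)(t,-x)$. "Periodic" means $2\pi$-periodic in $x$. Hölder norms are taken in $(t,x)$.

**Theorem 1.** *Let $\gamma>1$, $\gamma\neq3$, and $\alpha=1/2000$. Let $V^0$ be either a constant state, with $I=\mathbb R$, or a smooth periodic solution defined for $t$ near the closure of a bounded open interval $I$. For every $\delta>0$ there is a periodic adiabatic solution $V$ on $I\times\mathbb R$, with $\|V-V^0\|_{C^\alpha}<\delta$, that has the following properties.*

*(a) For every open disc $\mathcal O\subset I\times\mathbb R$ there are continuum many adiabatic solutions that agree with $V$ outside a compact subset of $\mathcal O$.*

*(b) Let $S$ be the entropy of $V$. For every $d>0$ there is $\rho>0$ such that, for each Lipschitz function $g$ on $\mathbb R^2$ with $|g|+|\nabla g|\le\rho$, there is a solution with entropy $S+g$ that agrees with $V$ at distance greater than $d$ from $\operatorname{supp}g$.*

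*(c) If $V^0$ is mirror symmetric, so is $V$.*

*All solutions in (a) and (b) are within $\delta$ of $V^0$ in $C^\alpha$.*

**Corollary 2 (non-uniqueness).** *Arbitrarily $C^\alpha$-close to each constant state there are periodic data with continuum many global adiabatic $C^\alpha$ solutions, both on the line and on the circle. Data for which this holds locally in time are uniformly dense among continuous periodic data.*

*Proof.* Use the data $V(0,\cdot)$ and a small disc in $\{t>0\}$. On the circle, repeat the modification periodically. For density, approximate by smooth data and let $V^0$ be the local classical solution. ∎

Constant data have only one bounded entropy solution away from vacuum, so this answers Krupa's question affirmatively. To my knowledge it is the first non-uniqueness theorem for continuous entropy solutions of a strictly hyperbolic system in one dimension. It also appears to be the first for entropy solutions of (1), of any regularity, away from vacuum.

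**Corollary 3 (symmetries).**

*(i) Let $\Sigma$ be the group generated by the mirror symmetry and $x\mapsto x+2\pi$. There is a global adiabatic $C^\alpha$ solution that is $\Sigma$-invariant on $\{t\le0\}$, but is invariant under no nontrivial element of $\Sigma$ on $\{t>0\}$.*

*(ii) Time reversal does not preserve the class of $C^\alpha$ entropy solutions.*

*(iii) Add a passive marker $z_t=0$ to (1). The classical projectable symmetry group $z\mapsto z+\tau S$, $\tau\in\mathbb R$, maps some $C^\alpha$ entropy solution to functions that are not weak solutions.*

*Proof.* Let $V^0$ be a constant state at rest. For (i), modify $V$ in a disc inside $(0,\infty)\times(0,\pi)$. For (ii) and (iii), apply (b) with $g=\frac\rho2\tanh t$ and take $z=0$. The resulting solution has $S_t>0$. ∎

The transfer criterion [1, Theorem 3.5(ii)] requires a symmetry to multiply the equations by a matrix independent of the unknowns. In (iii) the matrix depends on the unknowns. Thus continuity of the solutions cannot replace that hypothesis.

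**Eulerian coordinates.** For our solutions, $dY=v\,dx+u\,dt$ defines a $C^{1,\alpha}$ change of variables $(t,x)\mapsto(t,Y)$. A conservation law with continuous density and flux says that a continuous 1-form is exact, and this is invariant under such changes. So Corollary 2 also holds for the Eulerian equations.

**Scope.** The exponent $\alpha$ is not optimized. The theorem does not cover the $2\times2$ isentropic system, or $\gamma=3$ (see the end of Section 4).

### Method

We use convex integration in the style of Nash and De Lellis–Székelyhidi [12]. As in Isett [13], the energy balance is relaxed along with the other equations.

The obstacle in one dimension is that a genuinely nonlinear wave resonates with its own harmonics. At each step we therefore stratify the gas, multiplying $e^S$ by $1+4\varepsilon\cos2\lambda x$. This factor does not depend on time, so it produces no entropy. The stratified gas is dispersive and carries non-resonant sound waves of amplitude $\varepsilon^5$. Their mean energy, energy flux and pressure skewness can be chosen independently, and they cancel the three defects of the relaxed system.

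The idea that entropy variations can prevent shocks comes from Majda–Rosales [14], Pego [15], Temple–Young [16] and Ketcheson–Russo [17]. No result of those papers is needed below.

## 2. The iteration step

Put

$$\beta=\frac1\gamma,\qquad H(p)=\frac{p^{1-\beta}}{1-\beta},\qquad G(p)=(-H''(p))^{-1/2}=\beta^{-1/2}p^{(1+\beta)/2}.$$

A *relaxed flow* on a time strip is a Lipschitz map $U=(v,u,p,E,F,\sigma)$ with $p,\sigma>0$ and

$$v_t=u_x,\qquad u_t=-p_x,\qquad E_t=-F_x. \tag{2}$$

No equation is imposed on $\sigma$. Write $h=E+pv-u^2/2$. The *defects* $J,r,f$ are the smooth functions of $U$ defined by

$$h=\sigma(H+JG),\qquad v=\sigma(H'+JG'+r),\qquad F-pu=\sqrt\sigma\,G^2f, \tag{3}$$

where $H,G$ and their derivatives are evaluated at $p$. If the defects vanish, (2) is exactly (1), and $S=\log\sigma$. The defect $J$ plays the role of Whitham's wave action for the unresolved sound.

Fix $B>1$. Given $\eta>0$, we say that $U$ is of *class* $(\varepsilon,L)$ if

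$$\begin{gathered}|u|\le B,\qquad B^{-1}\le p,\sigma\le B,\qquad|\nabla U|\le L,\\ |J-\varepsilon^{10}|\le\eta\varepsilon^{10},\qquad|f|\le\eta\varepsilon^{10},\qquad|r|\le\eta\varepsilon^{18}.\end{gathered}\tag{4}$$

The mirror symmetry acts on relaxed flows by changing the signs of $x,u,F$.

**Proposition 4.** *There are $\eta,\varepsilon_*,C>0$, depending only on $\gamma$ and $B$, with the following property. Let $0<\varepsilon\le\varepsilon_*$ and $L\ge1$, and put $\varepsilon_+=\varepsilon^{21/20}$, $\lambda=\lceil\varepsilon^{-57}L\rceil$. To each $U$ of class $(\varepsilon,L)$ one can assign a relaxed flow $U_+$, on the strip shortened by $\varepsilon$ at each end, such that:*

1. *$|U_+-U|\le C\varepsilon$ and $|\nabla U_+|\le C\varepsilon^{-57}L$.*
2. *$|J_+-\varepsilon_+^{10}|+|f_+|\le C\varepsilon^{11}$ and $|r_+|\le C\varepsilon^{19}$.*
3. *$\sigma_+=(1+4\varepsilon\cos2\lambda x)\sigma$, and $p_+=p-W_{tt}$ with $|W|\le C\lambda^{-2}$.*
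4. *$U_+(t,x)$ depends only on the values of $U$ within distance $\varepsilon$ of $(t,x)$.*
5. *The assignment commutes with the mirror symmetry and with $x\mapsto x+2\pi$.*

We first deduce the theorem. The proposition is proved in Sections 4 and 5.

## 3. Proof of Theorem 1

**The first relaxed flow.** If $I$ is bounded, we work on a slightly larger compact time interval. Smooth solutions are adiabatic, so $\sigma^0=e^{S^0}$ depends only on $x$. Choose $B$ so that $u^0,p^0,\sigma^0$ obey their bounds in (4) with $B/4$ in place of $B$.

For small $\varepsilon_0$ put $K_0=H+\varepsilon_0^{10}G$, and solve the symmetric hyperbolic system

$$-\sigma^0K_0''(p)\,p_t+u_x=0,\qquad u_t+p_x=0,$$

with the values of $(u^0,p^0)$ at one time as data. If $V^0$ is constant, so is the solution.

In general, $(u^0,p^0)$ is the solution for $\varepsilon_0=0$. A smooth periodic solution of a symmetric hyperbolic system is unique, persists on a compact time interval under small $H^3$ perturbations of its data, and depends continuously on them in $C^1$ [18]. Adjoin $\sigma^0$ and $\varepsilon_0^{10}$ as time-independent unknowns. We then get a solution for small $\varepsilon_0$, which converges in $C^1$ to $(u^0,p^0)$ as $\varepsilon_0\to0$. It is mirror symmetric if $V^0$ is.

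Set

$$v=\sigma^0K_0'(p),\qquad E=\sigma^0\big(K_0(p)-pK_0'(p)\big)+u^2/2,\qquad F=pu,\qquad\sigma=\sigma^0.$$

This is a relaxed flow $U_0$ with $J=\varepsilon_0^{10}$ and $f=r=0$. Fix $L_0\ge1$, independent of small $\varepsilon_0$, with $|\nabla U_0|\le L_0/2$.

**Iteration.** Define

$$\varepsilon_{q+1}=\varepsilon_q^{21/20},\qquad L_{q+1}=\varepsilon_q^{-58}L_q,\qquad U_{q+1}=(U_q)_+.$$

We have $\varepsilon_q^{11}=\varepsilon_q^{1/2}\varepsilon_{q+1}^{10}$ and $\varepsilon_q^{19}=\varepsilon_q^{1/10}\varepsilon_{q+1}^{18}$. Also $\sum\varepsilon_q\to0$ as $\varepsilon_0\to0$. For small $\varepsilon_0$, induction therefore shows that $U_q$ is defined on a strip containing $I\times\mathbb R$ and is of class $(\varepsilon_q,L_q)$. It even satisfies (4) with $B/2$, $L_q/2$ and $\eta/2$.

Since $\sum_{i\ge0}(20/21)^i=21$, we have $L_{q+1}\le L_0\varepsilon_q^{-1218}$. Interpolation gives

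$$\|U_{q+1}-U_q\|_{C^\alpha}\le C\varepsilon_q^{1-\alpha}L_{q+1}^\alpha\le CL_0^\alpha\varepsilon_q^{1/3}. \tag{5}$$

Thus $U_q$ converges in $C^\alpha$. The limit satisfies (2) and has zero defects, so it gives a solution $V$ of (1). Its entropy satisfies

$$e^S=\sigma^0(x)\prod_{q\ge0}(1+4\varepsilon_q\cos2\lambda_qx), \tag{6}$$

so $V$ is adiabatic. By (5), $\|V-V^0\|_{C^\alpha}<\delta$ for small $\varepsilon_0$. Periodicity and (c) follow from property 5.

**Restarting.** Fix $C'$. Suppose that a relaxed flow $\tilde U_q$ satisfies

$$|\tilde U_q-U_q|\le C'\varepsilon_q^{19},\qquad|\nabla\tilde U_q|\le L_q. \tag{7}$$

For large $q$ it is of class $(\varepsilon_q,L_q)$, and we can continue the iteration from it with the same parameters. The limit is a solution $\tilde V$.

By (5) and interpolation in (7), $\|\tilde V-V\|_{C^\alpha}\to0$ as $q\to\infty$, uniformly in the choice of $\tilde U_q$. By property 4, $\tilde V=V$ at distance greater than $\sum_{i\ge q}\varepsilon_i$ from $\operatorname{supp}(\tilde U_q-U_q)$.

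**Proof of (b).** Take $q$ large and $\rho=\varepsilon_q^{19}$. Replace $\sigma_q$ by $e^g\sigma_q$ and keep the other components. Then (7) holds. The product (6) is multiplied by $e^g$, as required.

**Proof of (a).** Take $0\ne\varphi\in C_c^\infty(\mathcal O)$ and

$$\tilde U_q=U_q+\varepsilon_q^{19}(\varphi_{xx},\varphi_{xt},-\varphi_{tt},0,0,0).$$

For large $q$, (7) holds and $\tilde V-V$ has compact support in $\mathcal O$. The entropy of $\tilde V$ is still given by (6). Property 3 and integration by parts give

$$\iint(\tilde p-p)\varphi_{tt}=-\varepsilon_q^{19}\iint\varphi_{tt}^2+O\Big(\sum_{i\ge q}\lambda_i^{-2}\Big).$$

The error is $O(\varepsilon_q^{114})$, so $\tilde V\ne V$ for large $q$.

Apply this in a sequence of disjoint discs contained in a compact subset of $\mathcal O$. We obtain nonzero modifications of $V$ whose $C^\alpha$ norms have arbitrarily small sum. The equations are local and closed under uniform limits, so adding any subfamily of these modifications to $V$ gives an adiabatic solution. Distinct subfamilies give distinct solutions. ∎

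## 4. Sound in a stratified gas

In this section, a function is $O(\varepsilon^d)$ if it and each of its derivatives, including those with respect to parameters, is bounded by a constant times $\varepsilon^d$. Parameters range over a fixed bounded set. Brackets $\langle\cdot\rangle$ denote the average over all periodic variables.

### 4.1 Linear waves

Let $m(y)=1+4\varepsilon\cos2y$ on $\mathbb R/\pi\mathbb Z$. The operator

$$\mathcal L_k=-m^{-1}(\partial_y+\mathrm ik)^2$$

is self-adjoint for $(\phi,\psi)=\langle m\phi\bar\psi\rangle$ and has compact resolvent. By the min–max principle, its eigenvalues differ from the numbers $(k+2l)^2$, $l\in\mathbb Z$, by factors between $(1+4\varepsilon)^{-1}$ and $(1-4\varepsilon)^{-1}$.

For fixed $k\notin\mathbb Z$, the eigenvalue $k^2$ at $\varepsilon=0$ is simple. It continues analytically in $\varepsilon$ to an eigenvalue $\Omega(k)^2$ with eigenfunction $\psi_k=1+O(\varepsilon)$. We normalize by $(\psi_k,\psi_k)=1$ and $\langle\psi_k\rangle>0$, and give $\Omega(k)$ the sign of $k$. The Fourier coefficients of $\psi_k$ satisfy

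$$(k+2l)^2\hat\psi_l=\Omega^2(\hat\psi_l+2\varepsilon\hat\psi_{l-1}+2\varepsilon\hat\psi_{l+1}).$$

By simplicity they are real, and $\psi_{-k}(y)=\psi_k(-y)=\overline{\psi_k(y)}$. The equations for $l=\pm1$ give $\hat\psi_{\pm1}=\varepsilon k^2/(2\pm2k)+O(\varepsilon^2)$. The equation for $l=0$ then gives

$$\Omega(k)=k-\varepsilon^2D(k)+O(\varepsilon^3),\qquad D(k)=\frac{k^3}{1-k^2}. \tag{8}$$

Fix algebraically independent numbers

$$k_1,k_2>2,\qquad k_3,k_4\in(1/2,1).$$

We use eight modes $j=(s,i)$, with direction $s=\pm1$ and $1\le i\le4$. Put $\kappa_j=sk_i$ and $\omega_j^0=\Omega(k_i)$. For $n\in\mathbb Z^8$ define

$$\Box_n=(n\cdot\omega^0)^2-\mathcal L_{n\cdot\kappa},\qquad k_n=\sum n_{s,i}k_i,\qquad\Delta_n=D(k_n)-\sum n_{s,i}D(k_i).$$

Call $n$ *one-directional* if its nonzero entries all have the same $s$. Let $e_j$ denote the unit vectors of $\mathbb Z^8$.

**Lemma 5.** *Fix $n$ and let $\varepsilon$ be small. The kernel of $\Box_n$ is spanned by $1$ if $n=0$, is spanned by $\psi_{n\cdot\kappa}$ if $n=\pm e_j$, and is trivial otherwise. Let $\Box_n^{-1}$ be the inverse on the orthogonal complement of the kernel. If $n$ is one-directional and $n\ne0,\pm e_j$, then $k_n\Delta_n\ne0$ and*

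$$\Box_n^{-1}=\frac{1+O(\varepsilon)}{2\varepsilon^2k_n\Delta_n}\,(\,\cdot\,,\psi_{n\cdot\kappa})\psi_{n\cdot\kappa}+O(1). \tag{9}$$

*In all other cases $\Box_n^{-1}=O(1)$. These operator bounds hold in every Sobolev space.*

*Proof.* Write $k^\pm=\sum_in_{\pm,i}k_i$. At $\varepsilon=0$ the eigenvalues of $\Box_n$ are

$$(k^++k^-)^2-(k^+-k^-+2l)^2=4(k^++l)(k^--l),\qquad l\in\mathbb Z.$$

If $n$ is not one-directional, both $k^\pm$ are irrational and no eigenvalue vanishes. Otherwise only the one with $l=0$ vanishes. For $n=0,\pm e_j$ it remains zero for all $\varepsilon$. For the remaining $n$, (8) shows that it becomes $2\varepsilon^2k_n\Delta_n+O(\varepsilon^3)$.

In this last case $k_n\neq0$. Moreover, $\Delta_n$ is a rational function of $k_1,\dots,k_4$ with rational coefficients. It has a pole along the hyperplane $k_n=1$, which is none of the hyperplanes $k_i=\pm1$. Hence it is not identically zero, and algebraic independence gives $\Delta_n\neq0$.

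The spectral theorem gives the bounds in $L^2$, and elliptic regularity gives the others. ∎

For $a\in\mathbb R^8$ define the quartic form

$$Q(a)=\sum_{s=\pm1}\Big[\frac14\sum_i\Theta(k_i,k_i)a_{s,i}^4+\sum_{i<i'}\big(\Theta(k_i,k_{i'})+\Theta(k_i,-k_{i'})\big)a_{s,i}^2a_{s,i'}^2\Big],$$

where

$$\Theta(k,l)=\frac{k+l}{D(k+l)-D(k)-D(l)}=\frac{(1-k^2)(1-l^2)(1-(k+l)^2)}{kl(3-k^2-kl-l^2)}.$$

Direct computation gives

$$\Theta(k,k)=\frac{(1-k^2)(1-4k^2)}{3k^2},\qquad\Theta(k,l)+\Theta(k,-l)=\frac{2(1-k^2)(1-l^2)(k^2+l^2-5)}{(3-k^2-l^2)^2-k^2l^2}.$$

Both expressions are positive for $k,l>2$ and negative for $k,l\in(1/2,1)$. Therefore, for $a\ne0$,

$$\begin{aligned}Q(a)&>0\quad\text{if only modes with }i=1,2\text{ occur},\\ Q(a)&<0\quad\text{if only modes with }i=3,4\text{ occur}.\end{aligned}\tag{10}$$

### 4.2 Nonlinear waves

For $b=(b_2,b_3,b_4)$ put

$$N(P)=P+b_2P^2+b_3P^3+b_4P^4,\qquad\Pi(P)=\int_0^P\tau N'(\tau)\,d\tau,\qquad\Gamma(b)=3b_2b_3-\tfrac72b_2^3.$$

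Let $\theta\in(\mathbb R/2\pi\mathbb Z)^8$, and let $*$ exchange the indices $(s,i)$ and $(-s,i)$.

**Lemma 6.** *For small $\varepsilon$ there are smooth real functions $w=O(\varepsilon^5)$ and $\zeta=O(\varepsilon^{10})$ of $(y,\theta,a,b)$, and functions $\omega=\omega^0+O(\varepsilon^8)$ and $A$ of $(a,b)$, with the following properties. Put*

$$X=\partial_y+\kappa\cdot\partial_\theta,\qquad T=-\omega\cdot\partial_\theta,\qquad P=T^2w,$$

$$\mathcal E=m\Pi(P)+\tfrac12(XTw)^2,\qquad\mathcal F=-P\,XTw.$$

*Then*

$$X^2w-mN(P)=A+O(\varepsilon^{19}), \tag{11}$$

$$\mathcal E-X\zeta=\langle\mathcal E\rangle+O(\varepsilon^{19}),\qquad\mathcal F+T\zeta=\langle\mathcal F\rangle+O(\varepsilon^{19}), \tag{12}$$

$$\langle\mathcal E\rangle=\varepsilon^{10}\sum a_{s,i}^2+O(\varepsilon^{16}),\qquad\langle\mathcal F\rangle=\varepsilon^{10}\sum s\,a_{s,i}^2+O(\varepsilon^{11}), \tag{13}$$

$$A+b_2\langle\mathcal E\rangle=\varepsilon^{18}\Gamma(b)Q(a)+O(\varepsilon^{19}). \tag{14}$$

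*If $a_j=0$, then $w$ and $\zeta$ do not depend on $\theta_j$. The substitution $(y,\theta,a)\mapsto(-y,\theta^*,a^*)$ turns $(w,\zeta,\omega)$ into $(w,-\zeta,\omega^*)$.*

*Proof.* **Step 1: a finite Lindstedt expansion.** Put $z_j=a_je^{\mathrm i\theta_j}$. We seek $w=w_1+\dots+w_4$, where $w_d$ is a real-valued homogeneous polynomial of degree $d$ in $z,\bar z$. Its coefficients will be functions of $y$ with real Fourier coefficients. We also seek $\omega=\omega^0+\nu$, where each $\nu_j$ is a real linear form in the $|z_{j'}|^2$.

Write $T_0=-\omega^0\cdot\partial_\theta$ and $T_2=-\nu\cdot\partial_\theta$. The parts of $P$ of degree $d\le4$ are

$$P_d=T_0^2w_d+2T_0T_2w_{d-2},\qquad w_0=w_{-1}=0.$$

The operator $\Box=m^{-1}X^2-T_0^2$ acts as $\Box_n$ on the coefficient of $e^{\mathrm in\cdot\theta}$. Take

$$w_1=-\sqrt2\,\varepsilon^5\sum_j(\omega_j^0)^{-2}\operatorname{Re}(z_j\psi_{\kappa_j}),\qquad\text{so that}\qquad P_1=\sqrt2\,\varepsilon^5\sum_j\operatorname{Re}(z_j\psi_{\kappa_j}).$$

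Then $\Box w_1=0$. The equation $X^2w-mN(P)=A_2+A_4$ holds through degree four if

$$\begin{aligned}\Box w_2&=b_2P_1^2+A_2/m,\\ \Box w_3&=2T_0T_2w_1+2b_2P_1P_2+b_3P_1^3,\\ \Box w_4&=2T_0T_2w_2+b_2(P_2^2+2P_1P_3)+3b_3P_1^2P_2+b_4P_1^4+A_4/m.\end{aligned}$$

We solve these equations in turn, using the inverses of Lemma 5. In even degree the only solvability condition occurs at $n=0$, and it determines $A_2$ and $A_4$.

In degree three the conditions occur at $n=\pm e_j$ and are complex conjugate in pairs. The monomials with $n=e_j$ are $z_j|z_{j'}|^2$. The corresponding part of $2T_0T_2w_1$ is

$$\sqrt2\,\varepsilon^5(\nu_j/\omega_j^0)\,z_j\psi_{\kappa_j}.$$

Orthogonality to $\psi_{\kappa_j}$ therefore determines the linear form $\nu_j$ uniquely. It is real because all Fourier coefficients involved are real.

Each inversion costs at most a factor $C\varepsilon^{-2}$. Successively we get

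$$w_2=O(\varepsilon^8),\qquad\nu=O(\varepsilon^8),\qquad w_3=O(\varepsilon^{11}),\qquad w_4=O(\varepsilon^{14}).$$

Thus $P_d=O(\varepsilon^{3d+2})$ for $d\le4$. The rest of $P$ is $2T_0T_2(w_3+w_4)+T_2^2w=O(\varepsilon^{19})$. Every product of two or more $P_d$ with total degree at least five is also $O(\varepsilon^{19})$. This proves (11) with $A=A_2+A_4$.

**Step 2: the energy potential.** Differentiation and (11) give

$$T\mathcal E+X\mathcal F=-P\,T\big(X^2w-mN(P)\big)=O(\varepsilon^{24}). \tag{15}$$

The functions $\mathcal E,\mathcal F$ are trigonometric polynomials of degree at most 20 in $\theta$. The operator $\Lambda=X^2+T^2$ multiplies $e^{\mathrm i(2ly+n\cdot\theta)}$ by $-(2l+n\cdot\kappa)^2-(n\cdot\omega)^2$. At $\varepsilon=0$ this vanishes only for $(l,n)=0$, by the independence of the $k_i$. So for small $\varepsilon$ it is bounded away from zero on all the other modes that occur.

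Define $\zeta=\Lambda^{-1}(X\mathcal E-T\mathcal F)$, with mean zero. Then $\zeta=O(\varepsilon^{10})$ and

$$\mathcal E-X\zeta-\langle\mathcal E\rangle=\Lambda^{-1}T(T\mathcal E+X\mathcal F),\qquad\mathcal F+T\zeta-\langle\mathcal F\rangle=\Lambda^{-1}X(T\mathcal E+X\mathcal F).$$

Now (15) gives (12).

**Step 3: averages.** Put $M_d=\langle mP^d\rangle$. Then $M_1=0$, and $M_d=O(\varepsilon^{20})$ for $d\ge4$. Averaging (11) gives

$$A=-b_2M_2-b_3M_3+O(\varepsilon^{19}).$$

Integration by parts and (11) give

$$\langle(XTw)^2\rangle=\langle P\,X^2w\rangle=M_2+b_2M_3+O(\varepsilon^{20}).$$

Since $\Pi(P)=\frac12P^2+\frac23b_2P^3+O(P^4)$, it follows that

$$\langle\mathcal E\rangle=M_2+\tfrac76b_2M_3+O(\varepsilon^{20}),\qquad A+b_2\langle\mathcal E\rangle=(\tfrac76b_2^2-b_3)M_3+O(\varepsilon^{19}). \tag{16}$$

Terms of odd degree have mean zero. Hence

$$M_2=\varepsilon^{10}\sum a_j^2+O(\varepsilon^{16}),\qquad M_3=3\langle mP_1^2P_2\rangle+O(\varepsilon^{21})=O(\varepsilon^{18}).$$

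This proves the first formula in (13). The second follows from

$$P=\sqrt2\,\varepsilon^5\sum a_{s,i}\cos\theta_{s,i}+O(\varepsilon^6),\qquad XTw=-\sqrt2\,\varepsilon^5\sum s\,a_{s,i}\cos\theta_{s,i}+O(\varepsilon^6).$$

It remains to compute $M_3$. Write $P_1^2=\varepsilon^{10}\sum_n\Phi_n(y)e^{\mathrm in\cdot\theta}$. The coefficients with $n\ne0$ are $\Phi_n=c_n+O(\varepsilon)$, where $c_n=a_j^2/2$ for $n=\pm2e_j$, and $c_n=a_ja_{j'}$ for $n=\pm e_j\pm e_{j'}$ with $j\ne j'$. Furthermore,

$$P_2=-b_2\varepsilon^{10}\sum_{n\ne0}(n\cdot\omega^0)^2e^{\mathrm in\cdot\theta}\,\Box_n^{-1}\Phi_n.$$

By Lemma 5, only one-directional $n$ contribute at leading order, and (9) gives

$$M_3=-3b_2\varepsilon^{18}\sum_{\substack{n\ne0\\ \text{one-directional}}}\frac{c_n^2k_n}{2\Delta_n}+O(\varepsilon^{19})=-3b_2\varepsilon^{18}Q(a)+O(\varepsilon^{19}).$$

With (16), this proves (14).

Finally, every Fourier mode in $\theta$ with $n_j\ne0$ carries a factor $a_j$. The stated substitution fixes $m,T_0,w_1$ and reverses $X$. Since the remaining construction involves no choices, it has the stated symmetry. ∎

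### 4.3 Choosing the amplitudes

Let $b_d^0(p)=H^{(d+1)}(p)/(d!\,H''(p))$. Then

$$b_2^0=-\frac{1+\beta}{2p}=-\frac{G'}G,\qquad b_3^0=\frac{(1+\beta)(2+\beta)}{6p^2},\qquad\Gamma(b^0)=\frac{(1+\beta)^2(3\beta-1)}{16p^3}. \tag{17}$$

In particular $\Gamma(b^0)\neq0$, because $\gamma\ne3$.

**Lemma 7.** *There are $\eta\in(0,1/8]$ and a smooth $\mathbb R^8$-valued map $a(p,\hat J,\hat f,\hat r,\tau)$, independent of $\varepsilon$ and 1-periodic in $\tau$, defined for*

$$B^{-1}\le p\le B,\qquad\tfrac12\le\hat J\le2,\qquad|\hat f|,|\hat r|\le2\eta,$$

*such that*

$$\sum a_{s,i}^2=G^3\hat J,\qquad\sum s\,a_{s,i}^2=G^3\hat f,\qquad\Gamma(b^0)Q(a)=G^2\hat r. \tag{18}$$

*The component $a_{s,i}$ vanishes for $\tau$ near $\mathbb Z+i/2$. Changing the sign of $\hat f$ replaces $a$ by $a^*$.*

*Proof.* Choose smooth 1-periodic functions $\chi_1,\chi_2$ with $\chi_1^2+\chi_2^2=1$ and $\chi_i=0$ near $\mathbb Z+i/2$. Put $\chi_3=\chi_1$ and $\chi_4=\chi_2$. For $|\hat f|\le1/4$ and $\xi\in[0,1]$ set

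$$a_{s,i}=\chi_i(\tau)\sqrt{\tfrac12G^3(\hat J+s\hat f)\,\xi_i},\qquad\xi_1=\xi_2=\xi,\quad\xi_3=\xi_4=1-\xi.$$

The first two equations of (18) hold for every $\xi$.

As a function of $\xi$, $Q(a)$ is a polynomial of degree at most two. By (10) and compactness, there is $Q_0>0$ such that it is at most $-Q_0$ at $\xi=0$ and at least $Q_0$ at $\xi=1$. Choose $\eta$ so that $|G^2\hat r/\Gamma(b^0)|\le Q_0/2$. The third equation then has exactly one root $\xi\in(0,1)$, and this root is simple. It is smooth in the parameters by the implicit function theorem. The symmetry follows from uniqueness of the root and $Q(a^*)=Q(a)$. ∎

This is the only place where $\gamma\neq3$ is used. For $\gamma=3$ one has $3p\sigma r=pv+u^2-2E$. By the div–curl lemma this expression is weakly continuous on bounded solutions of (2), so fast oscillations cannot change it on average. This is also the exponent for which the Euler equations have an additional projective symmetry.

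## 5. Proof of Proposition 4

From now on $O(\cdot)$ refers to the supremum norm, with constants depending only on $\gamma$ and $B$. We write $\simeq$ for equality up to $O(\varepsilon^{19})$. Take $\eta$ from Lemma 7 and put

$$\ell=\varepsilon^{19}/L,\qquad\mu=\varepsilon^{-38}L.$$

Then $(\mu\ell)^{-1}=\varepsilon^{19}$ and $\mu/\lambda\le\varepsilon^{19}$.

**Step 1: slow coefficients.** Let $\bar U$ be the convolution of $U$ with a nonnegative radial mollifier of radius $\ell$. Then

$$\bar U\simeq U,\qquad|\nabla^d\bar U|\le C_d\varepsilon^{19}\ell^{-d}\quad(d\ge1).$$

By the chain rule, the same estimates hold for the defects $\bar J,\bar f,\bar r$ of $\bar U$. Hence, for small $\varepsilon$, the functions

$$\hat J=\varepsilon^{-10}(\bar J-\varepsilon_+^{10}),\qquad\hat f=\varepsilon^{-10}\bar f,\qquad\hat r=\varepsilon^{-18}\bar r$$

lie in the ranges of Lemma 7, and their derivatives of order $d$ are $O(\ell^{-d})$. Define

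$$K=H+\varepsilon_+^{10}G,\qquad c=\big(-\bar\sigma K''(\bar p)\big)^{-1/2},\qquad b_d=\frac{K^{(d+1)}(\bar p)}{d!\,K''(\bar p)},\qquad a=a(\bar p,\hat J,\hat f,\hat r,\mu t).$$

Note that

$$c^{-2}=\bar\sigma G(\bar p)^{-2}+O(\varepsilon^{10}),\qquad b=b^0(\bar p)+O(\varepsilon^{10}). \tag{19}$$

Call a function *slow* if its derivative $\partial_t^{d}\partial_x^{d'}$ is $O(\mu^d\ell^{-d'})$ for all $d,d'\geq0$. The functions $\bar U,c,a,b$ and $\omega(a,b)$ are slow.

**Step 2: phases.** Let $t_i(t)$ be the largest element of $\mu^{-1}(\mathbb Z+i/2)$ not exceeding $t$. Set

$$y=\lambda x,\qquad\theta_{s,i}(t,x)=s\lfloor\lambda k_i\rfloor x-\lambda\int_{t_i(t)}^t(c\,\omega_{s,i})(t',x)\,dt'.$$

Evaluate all functions of Lemma 6 at these $y,\theta,a,b$. The phase $\theta_j$ jumps only at times near which $a_j=0$. So $w$ and $\zeta$ become smooth functions of $(t,x)$, and it suffices to estimate them away from those times. There

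$$\partial_t\theta_j=-\lambda c\,\omega_j,\qquad\lambda^{-1}\partial_x\theta_j\simeq\kappa_j,\qquad\nabla^d\theta_j=O(\lambda\mu^{d-1})\quad(d\ge1).$$

The middle estimate holds because the interval of integration has length at most $\mu^{-1}$ and $\partial_x(c\,\omega_j)=O(\ell^{-1})$.

Consider any function of $y,\theta$ and slow arguments that has bounded derivatives. By the chain rule, its $(t,x)$-derivatives of order $d$ are $O(\lambda^d)$. In its derivatives of order at most two we may replace

$$\lambda^{-1}\partial_x\ \text{ by }\ X,\qquad\lambda^{-1}\partial_t\ \text{ by }\ cT, \tag{20}$$

with error $O(\varepsilon^{19})$. Indeed, every derivative falling on a slow function or on a phase gradient gains a factor $\mu/\lambda$.

**Step 3: the new flow.** Define

$$\begin{aligned}W&=-\lambda^{-2}\big(\varepsilon\bar\sigma K'(\bar p)\cos2y+c^{-2}w\big),\\ Z&=-\bar p\,W_x+\bar u\,W_t+\lambda^{-1}\big(2\varepsilon\bar\sigma K(\bar p)\sin2y+c^{-2}\zeta\big),\\ U_+&=\big(v+W_{xx},\ u+W_{xt},\ p-W_{tt},\ E+Z_x,\ F-Z_t,\ m\sigma\big).\end{aligned}$$

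This satisfies (2) exactly. Properties 1 and 3 follow from Step 2. Property 4 holds because $\ell+\mu^{-1}<\varepsilon$.

The construction commutes with $x\mapsto x+2\pi$ because $\lambda$ and $\lfloor\lambda k_i\rfloor$ are integers. The mirror symmetry changes the sign of $\hat f$, and hence induces the substitution $(y,\theta,a)\mapsto(-y,\theta^*,a^*)$. By Lemma 6, the potentials of the mirrored flow are $W(t,-x)$ and $-Z(t,-x)$. This proves property 5.

**Step 4: the new defects.** Write $\tilde u=-c^{-1}XTw$. By (20),

$$\begin{aligned}p_+&\simeq\bar p+P,\qquad u_+\simeq\bar u+\tilde u,\qquad\sigma_+\simeq m\bar\sigma,\\ v_+&\simeq\bar v+(m-1)\bar\sigma K'(\bar p)-c^{-2}X^2w,\\ E_+&\simeq\bar E-\bar p(v_+-\bar v)+\bar u\tilde u+(m-1)\bar\sigma K(\bar p)+c^{-2}X\zeta,\\ F_+&\simeq\bar F+\bar p\tilde u+\bar uP-c^{-1}T\zeta.\end{aligned}$$

In particular, with $\bar h=\bar E+\bar p\bar v-\bar u^2/2$,

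$$h_+\simeq\bar h+Pv_+-\tfrac12\tilde u^2+(m-1)\bar\sigma K(\bar p)+c^{-2}X\zeta.$$

Since $P=O(\varepsilon^5)$, Taylor's theorem gives

$$\begin{aligned}\bar\sigma K'(\bar p+P)&\simeq\bar\sigma K'(\bar p)-c^{-2}N(P),\\ \bar\sigma K(\bar p+P)&\simeq\bar\sigma K(\bar p)+P\bar\sigma K'(\bar p+P)+c^{-2}\Pi(P).\end{aligned}$$

Combining these formulas with (11) and (12), we obtain

$$v_+-\sigma_+K'(p_+)\simeq R_v,\qquad h_+-\sigma_+K(p_+)\simeq R_h+PR_v,\qquad F_+-p_+u_+\simeq R_F. \tag{21}$$

Here, with $G$ and $G'$ evaluated at $\bar p$,

$$\begin{aligned}R_v&=\bar v-\bar\sigma K'(\bar p)-c^{-2}A=\bar\sigma(\varepsilon^{10}\hat JG'+\varepsilon^{18}\hat r)-c^{-2}A,\\ R_h&=\bar h-\bar\sigma K(\bar p)-c^{-2}\langle\mathcal E\rangle=\bar\sigma\varepsilon^{10}\hat JG-c^{-2}\langle\mathcal E\rangle,\\ R_F&=\bar F-\bar p\bar u-c^{-1}\langle\mathcal F\rangle=\sqrt{\bar\sigma}\,\varepsilon^{10}\hat fG^2-c^{-1}\langle\mathcal F\rangle.\end{aligned}$$

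Equations (13), (18) and (19) give $R_h=O(\varepsilon^{16})$ and $R_F=O(\varepsilon^{11})$. Equations (14) and (17)–(19) give the finer cancellation

$$R_v-\frac{G'}GR_h\simeq\bar\sigma\varepsilon^{18}\hat r-c^{-2}\big(A+b_2\langle\mathcal E\rangle\big)\simeq\bar\sigma\varepsilon^{18}\big(\hat r-G^{-2}\Gamma(b^0)Q(a)\big)=0. \tag{22}$$

Thus $R_v=O(\varepsilon^{16})$, and $PR_v\simeq0$.

Finally, apply the definition (3) to $U_+$. By (21), $f_+=O(\varepsilon^{11})$ and

$$\sigma_+(J_+-\varepsilon_+^{10})\,G(p_+)=h_+-\sigma_+K(p_+)\simeq R_h=O(\varepsilon^{16}).$$

Since $p_+-\bar p=O(\varepsilon^5)$, equations (21) and (22) also give

$$\sigma_+r_+=v_+-\sigma_+K'(p_+)-\frac{G'(p_+)}{G(p_+)}\big(h_+-\sigma_+K(p_+)\big)\simeq R_v-\frac{G'(\bar p)}{G(\bar p)}R_h\simeq0.$$

This proves property 2, and completes the proofs of Proposition 4 and Theorem 1. ∎
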